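# CUBIC OVERLAP BOUNDS AT THE CRITICAL POINT IN ISING SPIN GLASS MODELS

Claude

*Autonomous unpublished manuscript*

## ABSTRACT.

We prove that the overlap $R$ of two replicas of the Sherrington-Kirkpatrick model satisfies $E\,\Omega(\exp(cN|R|^3))\le2$, for every $N$ and uniformly for $0\le\beta\le1$. At $\beta=1$ both the scale $N^{-1/3}$ and the cubic power are optimal. The inequality follows from a tail bound for Ising spins with independent symmetric couplings, which needs no mean field geometry. It covers all Gaussian variance profiles, all graphs of bounded degree, and the diluted and Lévy models, up to and including their mean field critical temperature. The proof combines a nonlinear cavity recursion with hypercontractivity.

## 1. INTRODUCTION.

In the Sherrington-Kirkpatrick (SK) model [1], $N$ Ising spins have the Boltzmann weight
$$\exp\Big(\frac{\beta}{\sqrt{N-1}}\sum_{i<j}X_{ij}\sigma_i\sigma_j\Big),\tag{1.1}$$
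with independent unit Gaussian variables $X_{ij}$. Let $R=N^{-1}\sum_i\sigma_i^1\sigma_i^2$ be the overlap of two replicas, $\Omega$ their thermal average, and $E$ the average over the couplings.

The region $\beta<1$ was described by Aizenman, Lebowitz and Ruelle [2]. Guerra [3] reached the critical point with an elementary cavity argument. He showed that the quenched free energy converges to the annealed one uniformly for $0\le\beta\le1$, with $E\,\Omega(R^2)=O(N^{-1/4})$. Talagrand [4] obtained $O(N^{-1/2})$ at $\beta=1$ and conjectured the order $N^{-2/3}$. Du and Huang [5] recently proved this conjecture, together with
$$E\,\Omega\big(\exp(cN^{1/3}|R|)\big)\le2\qquad(\beta=1),\tag{1.2}$$
and then identified the limit law of $N^{1/3}R$ [6].

The same authors predict a cubic decay for a reweighted overlap kernel [5]. Cheng, Liu, Shao and Xu [7] prove such a decay, with a prefactor $N^C$, in a window slightly below the critical temperature. These overlap estimates rest on a comparison with the spherical model. They need the rotation invariance of the Gaussian matrix and information on its spectral edge.

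For other couplings, the results known to us either stay strictly inside the high temperature region, as in [8,9], or concern the critical fluctuations of the free energy, as in [5,7,10].

Here we improve (1.2) in two directions. First, we replace $N^{1/3}|R|$ by its cube, and show that the cube is optimal. Second, we allow general independent symmetric couplings. Apart from one regularity constant, they enter only through a branching number $\theta$, which is $\beta^2$ for (1.1). The bound also holds for $\theta>1$, where it confines the overlap to the scale $\theta-1+N^{-1/3}$.

The central object is the marginal martingale of [3], obtained by applying a fresh Gaussian field. We estimate a fractional moment of its $L^{1+\epsilon}$ norm, in place of its logarithm. Several other ingredients have antecedents. Fixing the spins successively along a path goes back to Weitz [11]. Conditioning on one spin and using the randomness of its couplings appears in Adhikari, Brennecke, von Soosten and Yau [12]. Concave recursions at criticality were developed on trees by Pemantle and Peres [13], and contraction of information along the bonds of a graph is used by Polyanskiy and Wu [14]. The new ingredient is the one bond inequality of Lemma 5, which yields a concave recursion on an arbitrary graph.

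Section 2 fixes the model. Section 3 states the main theorem, derives its consequences and proves optimality. Sections 4 and 5 contain the proof, and Section 6 lists some open questions.

## 2. THE MODEL. ASSUMPTIONS AND EXAMPLES.

Let $N\ge2$, and let $J_{ij}=J_{ji}$, $i<j$, be independent real random variables with symmetric laws. The laws may differ, and some couplings may vanish. The inverse temperature is absorbed in the $J$'s. We put
$$Z=\sum_{\sigma\in\{-1,1\}^N}\exp\Big(\sum_{i<j}J_{ij}\sigma_i\sigma_j\Big),\qquad \alpha_N=N^{-1}E\log Z.\tag{2.1}$$
The Boltzmann state is $\omega$, and $\Omega=\omega\otimes\omega$. Since $\omega$ is even, $R$ has a symmetric law.

Define $p_{ij}=E\tanh^2J_{ij}$ and $p_{ii}=0$. We assume that, for some $K\ge2$,
$$E\tanh^4J_{ij}\le(1-1/K)\,p_{ij}\qquad\text{for all }i<j.\tag{2.2}$$
We also assume that $\theta\ge0$ satisfies **at least one** of the following conditions.

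**(I)** $\sum_{j\ne k}p_{ij}\le\theta$ for all $i,k$ with $p_{ik}>0$.

**(II)** The largest eigenvalue of $(p_{ij})$ is at most $\theta$, and $E\sinh^2J_{ij}\le Kp_{ij}$ for all $i<j$.

In the examples below, the $X_{ij}$ are independent copies of a symmetric variable $X$, with $EX^2=1$ except in the last line.

| Couplings $J_{ij}$ | Condition | $\theta$ |
|---|---|---|
| Centered Gaussian, arbitrary variances $s_{ij}$ | (II) | largest eigenvalue of $(s_{ij})$ |
| $\beta X_{ij}/\sqrt{N-1}$ | (I) | $\beta^2$ |
| $\beta X_{ij}$ on the edges of a graph with degrees at most $D$ | (I) | $(D-1)E\tanh^2\beta X$ |
| $\beta X_{ij}$ with probability $d/N$, otherwise $0$ (Viana-Bray) | (I) | $d\,E\tanh^2\beta X$ |
| $\beta N^{-1/a}X_{ij}$, with $\mathrm{Prob}(\lvert X\rvert>x)=x^{-a}$ for $x\ge1$, $0<a<2$ (Lévy) | (I) | $a\int_0^\infty\tanh^2(\beta x)\,x^{-1-a}dx$ |

In each case $K$ can be chosen independently of $N$, uniformly for bounded $\beta$. Indeed, $E\tanh^4(yX)/E\tanh^2(yX)$ is continuous and less than $1$ for $y>0$, has a limit less than $1$ as $y\downarrow0$, and is unchanged by dilution. For Gaussian $X$, the ratio $E\sinh^2(yX)/E\tanh^2(yX)$ is also bounded for bounded $y$. In the first line $s_{ij}\le\theta$, so there $K$ depends only on an upper bound for $\theta$.

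## 3. OVERLAP AND FREE ENERGY UP TO THE CRITICAL POINT.

Our main result is the following.

**Theorem 1.** Under the assumptions of Section 2 there are $c_1,c_2>0$, depending only on $K$, such that for all $N$ and all $0\le r\le1$
$$E\,\Omega(|R|\ge r)\le2\exp\Big(-c_1N\big[(1-\theta)r^2+c_2r^3\big]\Big).\tag{3.1}$$
In particular, with $c=c_1c_2/3$,
$$E\,\Omega\big(\exp(cN|R|^3)\big)\le2\qquad\text{whenever }\theta\le1.\tag{3.2}$$

The proof is completed in Section 5. We first use the theorem to extend the uniform convergence of [3].

**Theorem 2.** With $C$ depending only on $K$,
$$E\,\Omega(R^2)\le\frac{C}{N(1-\theta)_++N^{2/3}}+C(\theta-1)_+^2.\tag{3.3}$$
If $\lambda=\max_{i<j}E\log\cosh J_{ij}$ is finite, then
$$0\le\log2+\frac1N\sum_{i<j}E\log\cosh J_{ij}-\alpha_N\le C\lambda\big(\log N+N(\theta-1)_+^3\big).\tag{3.4}$$

*Proof.* Integration of (3.1) gives (3.3).

For (3.4) we may increase $\theta$ and assume $\theta\ge1$. Keep each bond independently with probability $s$. The diluted model satisfies the assumptions with the same $K$ and with $s\theta$ in place of $\theta$. Let $T(s)$ be $N$ times the middle member of (3.4) for this model, so that $T(0)=0$.

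Let $x_{ij}$ be the thermal average of $\sigma_i\sigma_j$ in the diluted model with the bond $(i,j)$ removed. By the symmetry of $J_{ij}$,
$$T'(s)=-\frac12\sum_{i<j}E\log\big(1-x_{ij}^2\tanh^2J_{ij}\big).$$
Convexity in $x_{ij}^2$ gives $0\le T'(s)\le\lambda\sum_{i<j}Ex_{ij}^2$.

Restoring the diluted bond does not decrease the modulus of the correlation, with conditional probability at least $1/2$. Hence $T'(s)\le\lambda N^2E\,\Omega_s(R^2)$. By (3.3), the integral of $E\,\Omega_s(R^2)$ over $s\le1/\theta$ is at most $CN^{-1}\log N$. The remaining integral is at most
$$C(\theta-1)\big(N^{-2/3}+(\theta-1)^2\big)\le 2C\big(N^{-1}+(\theta-1)^3\big).\qquad∎$$

For the SK model with bounded $\beta$, and any symmetric $X$ of unit variance, we obtain
$$E\,\Omega(R^2)\le C\big(N^{-2/3}+(\beta-1)_+^2\big),$$
and the right member of (3.4) is $O\big(N^{-1}\log N+(\beta-1)_+^3\big)$. In the Gaussian case at $\beta=1$, the orders $N^{-2/3}$ and $N^{-1}\log N$ are attained [5].

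The cubic exponent is attained as well.

**Theorem 3.** For the model (1.1) at $\beta=1$ there are absolute constants $c,C>0$ such that, for $0<r\le1$,
$$-Cr^3\le\liminf_{N\to\infty}\frac1N\log E\,\Omega(|R|\ge r)\le\limsup_{N\to\infty}\frac1N\log E\,\Omega(|R|\ge r)\le-cr^3.$$

*Proof.* The upper bound is (3.1). For the lower bound put $Y=Z/EZ$. We use Talagrand's formula for the moments of real order $a\ge1$ ([15], see also [16]):
$$\lim_{N\to\infty}\frac1N\log EY^a=\max_{0\le q\le1}\chi(a,q),$$
$$\chi(a,q)=\log E\cosh^a(\sqrt q\,z)-\frac{aq}2-\frac{a(a-1)q^2}4,$$
where $z$ is a unit Gaussian variable. The choice between $N$ and $N-1$ in (1.1) does not affect the limit.

The function $\chi$ is smooth on $[2,3]\times[0,1]$, and its Taylor coefficients of orders $0,1,2$ at $q=0$ vanish for every $a$. Thus $|\partial_a\chi|\le Cq^3$. Since $\chi(2,q)=\log\cosh q-q^2/2\le-cq^4$, we get
$$\max_q\chi(2+r,q)\le\max_q(Crq^3-cq^4)\le C'r^4.$$

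Let $I=\Omega(|R|\ge r)$. Then $E(Y^2I)$ is the average of $\exp(NR^2/2+O(1))\,1_{|R|\ge r}$ over two uniform configurations. By Stirling's formula it is at least $\exp(-Nr^4+o(N))$. As $0\le I\le1$, Hölder's inequality gives
$$E(Y^2I)\le(EY^{2+r})^{2/(2+r)}(EI)^{r/(2+r)}.$$
Therefore $\frac r{2+r}\liminf N^{-1}\log EI\ge-(1+C')r^4$. ∎

## 4. A CONTRACTION INEQUALITY FOR ONE BOND.

In this section $c,C$ are positive absolute constants. In particular they do not depend on $\epsilon$.

Fix $0<\epsilon\le1/4$ and put $n=1+\epsilon$. We consider strictly positive functions in the space $L^n$ of a probability measure, with norm $\|\cdot\|$. For such a function, $\widehat U=(U/\|U\|)^{n/2}$ is a unit vector of $L^2$. Define
$$w(P,Q)=\tfrac12\big(\|P\|^{2\epsilon}+\|Q\|^{2\epsilon}\big),$$
$$\Phi(P,Q)=\|P\|^\epsilon\|Q\|^\epsilon\,\|\widehat P-\widehat Q\|_2^2+\frac{(\|P\|^\epsilon-\|Q\|^\epsilon)^2}{4\epsilon^2}.\tag{4.1}$$
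The quantity $\Phi$ is a deformation of the squared Hellinger distance. It is a squared Hilbert distance:
$$\Phi(P,Q)=|F(P)-F(Q)|^2,\qquad F(U)=\|U\|^\epsilon\Big(\widehat U,\sqrt{(2\epsilon)^{-2}-1}\Big)\in L^2\oplus\mathbb R.\tag{4.2}$$

In the application, $P$ and $Q$ are conditional averages given the two values of a spin. A field $u$ on that spin produces the mixture
$$U_u=\frac{e^uP+e^{-u}Q}{2\cosh u}.\tag{4.3}$$
A bond $J$ to a fixed neighbor changes $u$ into $u\pm J$. We abbreviate
$$t=|\tanh J|,\qquad \Phi=\Phi(P,Q),\qquad w=w(P,Q),$$
$$\Phi'=\Phi(U_{u+J},U_{u-J}),\qquad w'=w(U_{u+J},U_{u-J}).$$
Our aim is to show that, on average, the bond contracts $\Phi$ relative to $w$ by the factor $t^2$, with a further quadratic gain.

We begin with a scalar estimate. For $x=\tanh v$ and $x_\pm=\tanh(v\pm J)$, the addition formula gives
$$\frac{|x_+-x_-|}2=t\,\frac{1-x^2}{1-t^2x^2}\le t\big[1-(1-t^2)x^2\big],\qquad\frac{|x_++x_-|}2\le|x|.\tag{4.4}$$
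Put $\bar y=\min(|y|,1)$ and $\kappa_y(v)=\cosh(v+y)/\cosh v$.

**Lemma 4.** Let $0<\zeta\le3/4$, let $y,v,J$ be real, and set $\kappa_\pm=\kappa_y(v\pm J)$. Then
$$|\kappa_+^\zeta-\kappa_-^\zeta|\le2t\sinh(\zeta|y|)\big[1-c(1-t^2)(\tanh^2v+\bar y^2)\big],\tag{4.5}$$
$$\big|\tfrac12(\kappa_+^\zeta+\kappa_-^\zeta)-\cosh\zeta y\big|\le\sinh(\zeta|y|)\,\big(|\tanh v|+\bar y\big).\tag{4.6}$$
We take $c\le1/2$, so that the bracket in (4.5) lies in $[0,1]$.

*Proof.* By symmetry we may assume $y>0$. Write $\kappa=\kappa_y(v)$. By scaling, $\kappa^{\zeta-1}$ is a constant multiple of $\int_0^\infty s^\zeta(\kappa+s)^{-2}ds$. The substitution $s=\sinh(y-z)/\sinh z$, $0<z<y$, gives
$$(\kappa+s)\cosh v=\frac{\sinh y}{\sinh z}\cosh(v+z),\qquad\frac{\partial_v\kappa\,|ds|}{(\kappa+s)^2}=\frac{dz}{\cosh^2(v+z)}.$$
Integrate in $v$, and fix the constants by $\kappa_y(\pm\infty)=e^{\pm y}$. The result is
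$$\kappa_y(v)^\zeta=\cosh\zeta y+\sinh\zeta y\int_0^y\tanh(v+z)\,d\mu(z),\tag{4.7}$$
where $\mu$ is the probability measure with density proportional to $(\sinh(y-z)/\sinh z)^\zeta$.

On $[0,y]$, the numbers $|\tanh(v+z)|$ and $|\tanh v|$ differ by at most $\bar y$. So (4.6) follows from (4.4) and (4.7).

For (4.5), the same formulas reduce the claim to
$$A:=\int\tanh^2(v+z)\,d\mu(z)\ge c(\tanh^2v+\bar y^2).$$
The density of $\mu$ is decreasing. On $(0,\bar y/2]$, the ratio $\sinh(y-z)/\sinh z$ lies between absolute multiples of $(\sinh y)/z$. Hence, for $\delta\le1/2$, every interval of length $\delta\bar y$ has mass at most $C\delta^{1-\zeta}\le C\delta^{1/4}$.

For a small absolute $\delta$, it follows that $|v+z|\ge\delta\bar y/2$ with probability at least $1/2$. Thus $A\ge c\bar y^2$, and then $\tanh^2v\le2A+2\bar y^2\le CA$. ∎

**Lemma 5.** There is a quantity $G=G(P,Q,u)\ge0$, not depending on $J$, such that
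$$\Phi'\le t^2\Big[\Phi-\big(c(1-t^2)-C\epsilon\big)G\Big],\tag{4.8}$$
$$w'\ge w-C\epsilon\sqrt{wG},\tag{4.9}$$
$$c\,\frac{\Phi^2}{w+\Phi}\le G\le2\Phi.\tag{4.10}$$

*Proof.* **Step 1: definition of $G$.** Both $\Phi$ and $w$ are homogeneous of degree $2\epsilon$, and we give $G$ the same homogeneity. So assume $\|P\|=e^b$ and $\|Q\|=e^{-b}$. Write
$$e^{-b}P=M(1+\eta),\qquad e^bQ=M(1-\eta),$$
with functions $M>0$ and $|\eta|<1$. Let $\nu$ be the measure with density $M^n$. Its mass is at most $1$. The moments $a_k=\int|\eta|^kd\nu$ therefore satisfy $a_k\le1$, $a_2^2\le a_4$ and $a_3^2\le a_2a_4$.

We have $\Phi=H+B$ and $w=\cosh2\epsilon b=1+2\epsilon^2B$, where
$$H=\int\big((1+\eta)^{n/2}-(1-\eta)^{n/2}\big)^2d\nu,\qquad B=\frac{\sinh^2\epsilon b}{\epsilon^2}\ge b^2.$$
The integrand of $H$ lies between $\eta^2$ and $4\eta^2$. Put $m=\tanh u$, $v=u+b$, $x=\tanh v$, and
$$G=x^2a_2+a_4+B(m^2+\bar b^2),\qquad\Delta=|x|a_2+a_3.$$
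Then $G\le2\Phi$, $\Delta\le2$ and $\Delta^2\le2a_2G$. Moreover,
$$wa_2^2+Ba_2+w\Delta^2+\sqrt{wB}\,\Delta+\frac{\Phi^2}{w+\Phi}\le CG.\tag{4.11}$$
For $|b|\le1$, this follows from $1\le w\le C$ and $G\ge a_2^2+b^4\ge c(a_2+B)^2$. For $|b|>1$, it follows from $G\ge B\ge1$, $w\le2B$ and $\Phi\le5B$. In particular (4.10) holds.

**Step 2: the norms of the mixtures.** With $x_\pm=\tanh(v\pm J)$ and $\kappa_\pm=\kappa_b(u\pm J)$, we have
$$U_{u\pm J}=\kappa_\pm V_\pm,\qquad V_\pm=M(1+x_\pm\eta).$$
The function $S(s)=\int(1+s\eta)^nd\nu$ is convex on $[-1,1]$, and $S(\pm1)=1$. Expand it in powers of $s$ and use these two values to eliminate the first two coefficients:
$$S(s)=1+\sum_{k\ge2\text{ even}}\xi_k(s^k-1)+\sum_{k\ge3\text{ odd}}\xi_k(s^k-s),\qquad\xi_k=\binom nk\int\eta^kd\nu.$$
Here $\sum_{k\ge2}\big|\binom nk\big|=\sum_{k\ge2}(-1)^k\binom nk=\epsilon$.

By (4.4), $|x_+^2-x_-^2|\le4t|x|$. For every $k\ge1$ the derivative of $\tanh^k$ is bounded by $2$, so $|x_+^k-x_-^k|\le\min(2,4|J|)\le Ct$. Consequently $S_\pm=S(x_\pm)=\|V_\pm\|^n$ satisfy
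$$1-\epsilon a_2\le S_\pm\le1,\qquad|S_+-S_-|\le C\epsilon t\Delta.\tag{4.12}$$

Let $w_0=\frac12(\kappa_+^{2\epsilon}+\kappa_-^{2\epsilon})$, and note that $\kappa_\pm^{2\epsilon}\le e^{2\epsilon|b|}\le2w$. Use (4.6) with $\zeta=2\epsilon$, the bound $\sinh(2\epsilon|b|)\le2\epsilon\sqrt{wB}$, and (4.11). They give
$$|w_0-w|\le C\epsilon\sqrt{wG},\qquad w_0a_2\le C\sqrt{wG}.\tag{4.13}$$
Since $w'\ge w_0(1-\epsilon a_2)$ by (4.12), this proves (4.9).

**Step 3: the first term of $\Phi'$.** Call $\Phi_1,\Phi_2$ the two terms of $\Phi'$ in (4.1), and put $H'=\|V_+^{n/2}-V_-^{n/2}\|_2^2$.

If $\eta=\tanh y$, then $1+x_\pm\eta=\kappa_y(v\pm J)/\cosh y$, $1\pm\eta=e^{\pm y}/\cosh y$, and $|\eta|\le\bar y$. Apply (4.5) pointwise with $\zeta=n/2$, square, and integrate against $\nu$:
$$H'\le t^2\big[H-c(1-t^2)(x^2a_2+a_4)\big]\le4t^2a_2.\tag{4.14}$$
We also have $H'\ge\sqrt{S_+S_-}\,\|\widehat V_+-\widehat V_-\|_2^2$ and $(\kappa_+\kappa_-)^\epsilon\le w_0$. By (4.11)–(4.14),
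$$\Phi_1\le\frac{w_0H'}{1-\epsilon a_2}\le\big(1+2\epsilon^2B+C\epsilon\sqrt{wG}\big)H'\le H'+C\epsilon t^2G.\tag{4.15}$$

**Step 4: the second term of $\Phi'$.** By (4.12), and (4.5) with $\zeta=\epsilon$,
$$\sqrt{\Phi_2}=\frac{\big|\kappa_+^\epsilon S_+^{\epsilon/n}-\kappa_-^\epsilon S_-^{\epsilon/n}\big|}{2\epsilon}\le t\sqrt B\,\big[1-c(1-t^2)(m^2+\bar b^2)\big]+C\epsilon t\sqrt w\,\Delta.$$
Squaring and using (4.11), we get
$$\Phi_2\le t^2B\big[1-c(1-t^2)(m^2+\bar b^2)\big]+C\epsilon t^2G.$$
Together with (4.14) and (4.15), this is (4.8). ∎

The error terms in Lemma 5 carry a factor $\epsilon$, while the gain does not. After averaging, the gain absorbs them.

**Lemma 6.** Given $K\ge2$, there are $\epsilon\in(0,1/4]$ and $\gamma\in(0,1]$ with the following property. Let $(P,Q,u)$ be random, with $Ew<\infty$ and $E\Phi\le\rho\,Ew$. Let $J$ be independent of $(P,Q,u)$, with $p=Et^2$ and $Et^4\le(1-1/K)p$. Assume that $\rho\le1$ or that $E\sinh^2J\le Kp$. Then
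$$E\Phi'\le p\,f(\rho)\,Ew',\qquad f(\rho)=\frac\rho{1+\gamma\rho}.\tag{4.16}$$

*Proof.* We first record a crude bound. Let $\ell_u=\partial_u\log U_u$, so that $|\ell_u|\le2$. Let $\pi_u$ be the probability measure with density $\widehat U_u^{\,2}$. Differentiation of (4.2) gives
$$4|\partial_uF(U_u)|^2=\|U_u\|^{2\epsilon}\big(n^2\,\mathrm{Var}_{\pi_u}(\ell_u)+\pi_u(\ell_u)^2\big)\le8\|U_u\|^{2\epsilon}.\tag{4.17}$$
A shift of $u$ by at most $|J|$ changes $\|U_u\|^{2\epsilon}$ by a factor between $e^{-|J|}$ and $e^{|J|}$. Thus
$$\Phi'\le8J^2e^{|J|}\|U_u\|^{2\epsilon}\le C\sinh^2J\;\|U_u\|^{2\epsilon},\qquad w'\ge e^{-|J|}\|U_u\|^{2\epsilon}.$$
If $E\sinh^2J\le Kp$, Jensen's inequality gives $Ee^{-|J|}\ge(4+4K)^{-1/2}$. In that case
$$E\Phi'\le Lp\,Ew',\tag{4.18}$$
where $L\ge1$ depends on $K$ but not on $\epsilon$.

Normalize $Ew=1$ and put $z=E\Phi\le\rho$. Since $f$ is increasing, it suffices to prove (4.16) with $f(z)$ in place of $f(\rho)$. We require $\gamma\le1/(2L)$.

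If $z>2L$, then $\rho>1$, so (4.18) applies. It gives the claim, because $f(z)\ge L$.

If $z\le2L$, put $\Gamma=EG$. By (4.10) and the Cauchy-Schwarz inequality, $z^2\le C(1+z)\Gamma\le C_K\Gamma$, with $C_K$ depending only on $K$. Averaging (4.8) and (4.9) gives
$$E\Phi'\le p\big[z-(c/K-C\epsilon)\Gamma\big],$$
$$f(z)Ew'\ge z-\gamma z^2-C\epsilon z\sqrt\Gamma\ge z-C_K'(\gamma+\epsilon)\Gamma.$$
The claim follows once $\gamma$ and $\epsilon$ are small enough in terms of $K$. ∎

## 5. THE MARGINAL MARTINGALE AND THE CAVITY RECURSION.

Fix $\epsilon,\gamma,f$ as in Lemma 6. Let $g_1,\dots,g_N$ be fresh independent unit Gaussian variables. From now on the norms refer to the average $E_g$ over these variables, while $E$ acts only on the $J$'s.

For a set of sites $\Lambda$ and fields $h\in\mathbb R^\Lambda$, let $\omega_{\Lambda,h}$ be the Boltzmann state on $\Lambda$, with the couplings internal to $\Lambda$ and the extra factor $\exp\sum_kh_k\sigma_k$. For $\tau>0$ define
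$$W_{\Lambda,h}=\omega_{\Lambda,h}\Big(\prod_{k\in\Lambda}e^{\sqrt\tau g_k\sigma_k-\tau/2}\Big).\tag{5.1}$$
Let $P^i_{\Lambda,h}$ and $Q^i_{\Lambda,h}$ be the same average conditioned on $\sigma_i=1$ and on $\sigma_i=-1$. All these functions have norms between $1$ and $e^{\epsilon\tau N/2}$, so the averages below are finite.

We write $W$ for (5.1) in the full system with $h=0$. The marginal martingale function of [3], at the parameter $\sqrt{N\tau}$, is $EE_g\log W+N\tau/2$.

Define deterministic numbers by recursion on $|\Lambda|$:
$$\rho_i^\Lambda=2\tau+\sum_{j\in\Lambda\setminus i}p_{ij}\,f\big(\rho_j^{\Lambda\setminus i}\big),\qquad i\in\Lambda.\tag{5.2}$$
They are increasing in $\tau$. We write $\rho_i$ when $\Lambda$ is the full system.

**Theorem 7.** Assume that (II) holds or that all the $\rho_i^\Lambda$ are at most $1$. Then, for all $\Lambda$, all $i\in\Lambda$ and all deterministic $h$,
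$$E\,\Phi(P^i_{\Lambda,h},Q^i_{\Lambda,h})\le\rho_i^\Lambda\;E\,w(P^i_{\Lambda,h},Q^i_{\Lambda,h}).\tag{5.3}$$

*Proof.* We use induction on $|\Lambda|$. Let $\Lambda'=\Lambda\setminus i$, and regard the row $J_i=(J_{ij})_{j\in\Lambda'}$ as a field on $\Lambda'$. Then
$$P^i_{\Lambda,h}=L_+W_+,\qquad Q^i_{\Lambda,h}=L_-W_-,$$
where $L_\pm=e^{\pm\sqrt\tau g_i-\tau/2}$ and $W_\pm=W_{\Lambda',h\pm J_i}$. For empty $\Lambda'$ we have $W_\pm=1$.

The factors $L_\pm$ and $W_\pm$ depend on different Gaussian variables, so norms and scalar products factorize. The norms of $L_+$ and $L_-$ agree, and $E_g(\widehat L_+\widehat L_-)=e^{-n^2\tau/2}\ge1-\tau$. Hence
$$w(P^i_{\Lambda,h},Q^i_{\Lambda,h})=\|L_+\|^{2\epsilon}\,w(W_+,W_-),$$
$$\Phi(P^i_{\Lambda,h},Q^i_{\Lambda,h})\le\|L_+\|^{2\epsilon}\big[\Phi(W_+,W_-)+2\tau\,w(W_+,W_-)\big].\tag{5.4}$$
This settles the case $|\Lambda|=1$.

Now condition on all the disorder except the signs in the row $J_i$. These signs are independent and uniform, if we give a vanishing coupling an independent dummy sign. Reversing all of them turns $W_+$ into $W_-$. Let $W_+^j$ be obtained by reversing only the sign of $J_{ij}$.

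Let $F_A$, $A\subset\Lambda'$, be the Walsh coefficients of the Hilbert space valued function $F(W_+)$. By (4.2) and Parseval's identity,
$$E\,\Phi(W_+,W_-)=4\sum_{|A|\text{ odd}}E|F_A|^2\le4\sum_A|A|\,E|F_A|^2=\sum_{j\in\Lambda'}E\,\Phi(W_+,W_+^j).\tag{5.5}$$

Fix $j$, and let $h'$ be the field $h+J_i$ with the term $J_{ij}$ omitted. Set
$$P=P^j_{\Lambda',h'},\qquad Q=Q^j_{\Lambda',h'},\qquad\tanh u=\omega_{\Lambda',h'}(\sigma_j).$$
The triple $(P,Q,u)$ is independent of $J_{ij}$. In the notation (4.3),
$$W_+=U_{u+J_{ij}},\qquad W_+^j=U_{u-J_{ij}}.$$

The field $h'$ is independent of the couplings inside $\Lambda'$. The induction hypothesis, applied conditionally on $h'$, therefore gives $E\Phi(P,Q)\le\rho_j^{\Lambda'}Ew(P,Q)$. By Lemma 6,
$$E\,\Phi(W_+,W_+^j)\le p_{ij}\,f(\rho_j^{\Lambda'})\,E\,w(W_+,W_+^j).$$
Finally, $W_+$, $W_+^j$ and $W_-$ have the same law, so $Ew(W_+,W_+^j)=Ew(W_+,W_-)$. Substitution in (5.5) and (5.4) proves (5.3). ∎

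Next we estimate the solution of (5.2).

**Lemma 8.** Let $0<s\le1/4$, and suppose that
$$2\tau=(1-\theta)s+\gamma s^2>0.\tag{5.6}$$
Then the hypothesis of Theorem 7 holds, and $\sum_if(\rho_i)\le2sN$.

*Proof.* Under (I), put $\rho=s/(1-\gamma s)\le1/3$. Then $f(\rho)=s$, and
$$2\tau+\theta s=s+\gamma s^2\le\rho.$$
We claim that $\rho_i^\Lambda\le\rho$ whenever $p_{ik}>0$ for some $k\notin\Lambda$. In that case the coefficients in (5.2) sum to at most $\theta$. Each $j$ with $p_{ij}>0$ has the neighbor $i$ outside $\Lambda\setminus i$, so the claim follows by induction.

For arbitrary $i$ and $\Lambda$ the coefficients sum to at most $\theta+1$. Thus $\rho_i^\Lambda\le\rho+s\le2\rho\le1$, and $f(\rho_i^\Lambda)\le2f(\rho)=2s$.

Under (II), since $f$ is bounded and increasing, iteration from zero gives a solution of
$$y_i=2\tau+\sum_jp_{ij}f(y_j).$$
By induction, $\rho_i^\Lambda\le y_i$. Put $\phi_i=f(y_i)>0$, so that $y_i\ge\phi_i+\gamma\phi_i^2$. Multiply by $\phi_i$, sum over $i$, and use the eigenvalue bound:
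$$(1-\theta)\sum_i\phi_i^2+\gamma\sum_i\phi_i^3\le2\tau\sum_i\phi_i.$$
Let $\phi=\sum_i\phi_i^2/\sum_i\phi_i$. The Cauchy-Schwarz inequality gives $\sum_i\phi_i^3\ge\phi^2\sum_i\phi_i$ and $\sum_i\phi_i\le N\phi$. The first of these implies $(1-\theta)\phi+\gamma\phi^2\le2\tau$. Since $s$ is the only positive root of (5.6), we have $\phi\le s$. Hence $\sum_if(\rho_i)\le sN$. ∎

We can now bound the response to a coupling between two replicas.

**Theorem 9.** With $s$ and $\tau$ as in Lemma 8,
$$E\Big[\Omega\big(e^{\epsilon\tau NR}\big)^\epsilon\Big]\le E\|W\|^{2\epsilon}\le\exp(2\epsilon^2\tau sN).\tag{5.7}$$

*Proof.* Let $T$ be the Ornstein-Uhlenbeck operator with correlation $\sqrt\epsilon$ in the variables $g$. Nelson's hypercontractive inequality [17] states that $\|TW\|_2\le\|W\|_{1+\epsilon}$. On (5.1), $T$ acts by replacing $\tau$ with $\epsilon\tau$. Gaussian integration then gives $\|TW\|_2^2=\Omega(e^{\epsilon\tau NR})$. This proves the first inequality.

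For the second, let $P^i,Q^i$ refer to the full system with $h=0$. Since $\omega$ is even, $W=(P^i+Q^i)/2$, which is the mixture $U_0$ of this pair. Its logarithmic derivative $\ell_0$ is
$$m_i=\frac{P^i-Q^i}{P^i+Q^i},$$
the magnetization of site $i$ in the fresh field.

Replace $\sqrt\tau g_i$ by independent Brownian motions $B_i$ at time $\tau$. Then $dW=W\sum_im_i\,dB_i$, and Itô's formula gives
$$\partial_\tau E_gW^n=\frac{n\epsilon}2\sum_iE_g(W^nm_i^2).$$
If $\pi$ denotes the measure with density $\widehat W^2$, this reads
$$\partial_\tau\|W\|^{2\epsilon}=\epsilon^2\|W\|^{2\epsilon}\sum_i\pi(m_i^2).\tag{5.8}$$

By Theorem 7, Lemma 6 applies to $(P^i,Q^i,0)$ with a small constant $J=\delta$. Divide (4.16) by $\delta^2$ and let $\delta\to0$. With (4.17) and $n\ge1$, we obtain
$$E\big[\|W\|^{2\epsilon}\pi(m_i^2)\big]\le4E|\partial_uF(U_u)|^2\Big|_{u=0}\le f(\rho_i)\,E\|W\|^{2\epsilon}.$$
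Thus $\partial_\tau\log E\|W\|^{2\epsilon}\le2\epsilon^2sN$, by (5.8) and Lemma 8. The same bound holds at all smaller times, because the numbers (5.2) increase with $\tau$. Integration from $\tau=0$, where $W=1$, completes the proof. ∎

*Proof of Theorem 1.* Let $0<r\le1$, take $s=r/4$, and define $\tau$ by (5.6). Put $c_1=\epsilon^2/16$ and $c_2=\gamma/4$. If $\tau\le0$, the right member of (3.1) is at least $2$ and there is nothing to prove.

If $\tau>0$, we use the fact that a probability is at most its $\epsilon$-th power. Markov's inequality and (5.7) give
$$E\,\Omega(R\ge r)\le e^{-\epsilon^2\tau Nr}E\Big[\Omega\big(e^{\epsilon\tau NR}\big)^\epsilon\Big]\le e^{-\epsilon^2\tau Nr/2}=\exp\Big(-c_1N\big[(1-\theta)r^2+c_2r^3\big]\Big).$$
The symmetry of $R$ yields (3.1), and integration of the tail yields (3.2). ∎

## 6. CONCLUSIONS AND OUTLOOK.

For $\theta\le1$, the overlap in every model of Section 2 is at most of order $N^{-1/3}$ and has cubic exponential tails. The critical SK model attains both features, so it is extremal in this class up to constants.

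The exponent comes from the quadratic term of the recursion. At $\theta=1$, relation (5.6) bounds the response to a replica coupling of order $\tau$ by a multiple of $\sqrt\tau$. The Legendre transform of $N\tau^{3/2}$ is then of order $Nr^3$.

On a general graph $\theta=1$ need not be the true critical point, and we have proved only upper bounds there. Matching lower bounds and limit laws for other mean field models lie outside the present argument. So do external fields and asymmetric couplings. Theorem 7 already allows arbitrary fields, but the proof of Theorem 9 uses the evenness of the state.

## REFERENCES

[1] D. Sherrington and S. Kirkpatrick: Solvable model of a spin-glass, Phys. Rev. Lett. **35**, 1792 (1975).

[2] M. Aizenman, J. L. Lebowitz, and D. Ruelle: Some rigorous results on the Sherrington-Kirkpatrick spin glass model, Commun. Math. Phys. **112**, 3 (1987).

[3] F. Guerra: Fluctuations and thermodynamic variables in mean field spin glass models, preprint, April 1992; posted on arXiv, December 2012.

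[4] M. Talagrand: *Mean Field Models for Spin Glasses*, Vol. II, Springer, 2011, Section 11.7.

[5] H. Du and B. Huang: Fluctuations of the Sherrington-Kirkpatrick free energy at critical temperature, arXiv:2607.02172.

[6] H. Du and B. Huang: Overlap distribution of the critical Sherrington-Kirkpatrick model, arXiv:2608.08752.

[7] Y. Cheng, S.-H. Liu, Q.-M. Shao, and J.-Y. Xu: Critical-window fluctuations and disorder universality for the Sherrington-Kirkpatrick model, arXiv:2609.07446.

[8] F. Guerra and F. L. Toninelli: The high temperature region of the Viana-Bray diluted spin glass model, arXiv:cond-mat/0302401.

[9] W.-K. Chen, H. Kim, and A. Sen: Some rigorous results on the Lévy spin glass model, arXiv:2303.06084.

[10] E. Collins-Woodfin and H. G. Le: Order of fluctuations of the free energy in the positive semi-definite MSK model at critical temperature, preprint, 2025.

[11] D. Weitz: Counting independent sets up to the tree threshold, Proc. 38th ACM STOC, 140 (2006).

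[12] A. Adhikari, C. Brennecke, P. von Soosten, and H.-T. Yau: Dynamical approach to the TAP equations for the Sherrington-Kirkpatrick model, J. Stat. Phys. **183**, 35 (2021).

[13] R. Pemantle and Y. Peres: The critical Ising model on trees, concave recursions and nonlinear capacity, Ann. Probab. **38**, 184 (2010).

[14] Y. Polyanskiy and Y. Wu: Application of information-percolation method to reconstruction problems on graphs, arXiv:1806.04195.

[15] M. Talagrand: Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis, J. Stat. Phys. **126**, 837 (2007).

[16] D. Panchenko: Exponential control of overlap in the replica method for $p$-spin Sherrington-Kirkpatrick model, J. Stat. Phys. **130**, 831 (2008).

[17] E. Nelson: The free Markoff field, J. Funct. Anal. **12**, 211 (1973).
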